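\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{props}[theorem]{Properties}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Discrete polynomial averages in several variables]{Sharp $\ell^p$-improving inequalities for discrete polynomial averages in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

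\begin{abstract}
We determine, up to a factor $N^\eps$, every $\ell^p\to\ell^q$ norm of the discrete averages along the Parsell--Vinogradov and Arkhipov--Chubarikov--Karatsuba surfaces, in any number of variables and any degree. In the interior of the scale-invariant range we remove this factor.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
In \cite{HKLMY}, Han, Kova\v c, Lacey, Madrid, and Yang asked for the optimal range of $\ell^p$-improving inequalities for the discrete average
\begin{equation}\label{E:average}
\A_Nf(x):=\frac1{N^k}\sum_{n\in[N]^k}f(x+\Phi(n)),\qquad [N]:=\{0,1,\dots,N-1\},
\end{equation}
when $k=1$ and $\Phi$ is the moment curve. Dendrinos, Hughes, and Vitturi \cite{DHV} conjectured the size of the norm for every pair of exponents, up to a factor $N^\eps$.

This article solves the corresponding problem in several variables. The moment curve is then replaced by the \textit{canonical polynomial map}
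\[
\Phi:\Z^k\longrightarrow\Z^\Gamma,\qquad\Phi(n):=(n^\gamma)_{\gamma\in\Gamma},
\]
where $\Gamma$ is a finite set of nonzero multi-indices. These are the model operators in the theory of discrete Radon transforms, since every polynomial map is an affine image of a canonical one. We assume that $\Gamma$ contains the standard basis vectors $e_1,\dots,e_k$, and that
\begin{gather}
\tag{$G1$}\label{G1}\gamma\in\Gamma,\quad0\neq\beta\leq\gamma\quad\Longrightarrow\quad\beta\in\Gamma;\\
\tag{$G2$}\label{G2}\gamma\in\Gamma,\quad\gamma_j>0=\gamma_i\quad\Longrightarrow\quad\gamma-e_j+e_i\in\Gamma.
\end{gather}
Both conditions hold for the \textit{Parsell--Vinogradov system} $\{1\leq|\gamma|\leq d\}$. More generally, they hold for the \textit{Arkhipov--Chubarikov--Karatsuba systems}
\[
\{\gamma:1\leq|\gamma|\leq d,\ \gamma_i\leq d_i\text{ for all }i\},\qquad d,d_1,\dots,d_k\geq1.
\]

For $A\subset\{1,\dots,k\}$, let $K_A$ be the sum of $|\gamma|$ over all $\gamma\in\Gamma$ with $\supp\gamma\subset A$, and let $K:=K_{\{1,\dots,k\}}$. For $1\leq p\leq q\leq\infty$, put
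\begin{equation}\label{E:kappa}
\theta:=\frac1p-\frac1q,\qquad
\kappa(p,q):=\max\Big\{\frac k{p'},\ \frac kq,\ \max_{A\subset\{1,\dots,k\}}\big(|A|-K_A\theta\big)\Big\}.
\end{equation}
Our first theorem identifies the norm of $\A_N$.

\begin{theorem}\label{T:main}
Let $\Gamma$ satisfy \eqref{G1} and \eqref{G2}, and let $1\leq p\leq q\leq\infty$. For every $\eps>0$ and $N\geq1$,
\begin{equation}\label{E:main}
N^{\kappa(p,q)-k}\lesssim\|\A_N\|_{\ell^p(\Z^\Gamma)\to\ell^q(\Z^\Gamma)}\lesssim_\eps N^{\kappa(p,q)-k+\eps}.
\end{equation}
\end{theorem}

Let $\RR$ be the open polygon of points $(1/p,1/q)$, $1<p<q<\infty$, at which the term $k-K\theta$ strictly exceeds every other term in \eqref{E:kappa}.

\begin{theorem}\label{T:scale}
Under the same assumptions on $\Gamma$, the scale-invariant inequality
\begin{equation}\label{E:scale}
\|\A_Nf\|_{\ell^q}\lesssim N^{-K(\frac1p-\frac1q)}\|f\|_{\ell^p}
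\end{equation}
holds uniformly in $N$ whenever $(1/p,1/q)\in\RR$. It fails whenever $\kappa(p,q)>k-K\theta$.
\end{theorem}

\begin{corollary}\label{C:main}
Let $\Gamma$ be as above.
\begin{enumerate}
\item Let $0<\lambda<k$ and $p\leq q$. The discrete fractional integral
\[
\mathcal I_\lambda f(x):=\sum_{n\in\Z^k\setminus\{0\}}|n|^{-\lambda}f(x+\Phi(n))
\]
is bounded from $\ell^p$ to $\ell^q$ if $\lambda>\kappa(p,q)$, and unbounded if $\lambda<\kappa(p,q)$. It is also bounded if $\lambda=\kappa(p,q)$ and $(1/p,1/q)\in\RR$.
\item Let $P=(P_1,\dots,P_m)$ consist of integer linear combinations of the monomials $n^\gamma$, $\gamma\in\Gamma$, whose leading homogeneous parts are linearly independent. For $(1/p,1/q)\in\RR$, the average \eqref{E:average} with $P$ in place of $\Phi$ has $\ell^p(\Z^m)\to\ell^q(\Z^m)$ norm $O_P(N^{-\theta\sum_i\deg P_i})$.
\end{enumerate}
\end{corollary}

\begin{remark}
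Our subject is $k\geq2$. The proof also covers $k=1$, where \eqref{E:main} is the moment curve case of \cite[Conjecture 1]{DHV}. For curves, that conjecture predicts that $\RR$ is a triangle and that three examples govern all exponents. Neither feature persists in several variables (see Example \ref{Ex:sextic}). We do not remove the factor $N^\eps$ outside $\RR$, and we do not claim that the range in Corollary \ref{C:main}(2) is optimal for a general $P$.
\end{remark}

\section{Prior results and innovation}\label{S:prior}
\subsection{A historical overview}
Discrete fractional integrals along polynomial curves were studied by Stein and Wainger \cite{SW}, Pierce \cite{Pierce}, and Kim \cite{Kim}, among others. The single-scale averages are treated in \cite{HKLMY,DHV}, and their improving properties are an ingredient in the multilinear circle method \cite{KMPWW}.

In several variables, the sharp results known to us concern quadratic hypersurfaces. Kim \cite{Kim} treated the hyperbolic paraboloid in $\Z^3$, Dasu, Demeter, and Langowski \cite{DDL} treated elliptic paraboloids, and Han and Yang \cite{HY} recently treated spheres.

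For canonical maps of higher codimension, the best available tool has been the argument of \cite{HKLMY}. If $p\leq2\leq q$, the Hausdorff--Young inequality bounds $\|\A_N\|_{\ell^p\to\ell^q}$ by the $L^{1/\theta}$ norm of the multiplier. That norm is known up to $N^\eps$ from the mean value theorems of Guo and Zhang \cite{GZ} and of Guo and Zorin-Kranich \cite{GZK}, which extend those of \cite{BDG,Wooley}. For the Parsell--Vinogradov system, write $K_j$ for the value of $K_A$ when $|A|=j$. This route gives \eqref{E:scale}, up to $N^\eps$, when $p\leq2\leq q$ and
\begin{equation}\label{E:HY}
\theta^{-1}\geq\max\{2K/k,\ K_k-K_{k-1}+1\}.
\end{equation}
Since the mean value theorems are sharp, it can give no more before interpolation. On the line $q=p'$, Theorem \ref{T:scale} lowers both entries in \eqref{E:HY} by $1$. It also reaches up to vertices with $p>2$, which the Hausdorff--Young inequality does not see.

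The other main tool is Christ's method of refinements \cite{Christ}, used in the discrete setting in \cite{Kim,DHV}. It requires bounds for inhomogeneous Diophantine systems.

\subsection{Innovation of the paper}
We use neither mean value theorems nor bounds for Diophantine systems. Our starting point is Huang's work \cite{Huang} on Finner-like inequalities in the Heisenberg group. There, a family of projections whose kernels intersect in a complicated pattern is replaced by auxiliary maps with \textit{nested kernels}, weighted by the differences of consecutive weights. The two families are compared through a generalization of Finner's inequality \cite{Finner} that holds on sets with regular fibers, and general sets are then reduced to regular ones.

We apply this idea to each $\rho$-adic digit of a lattice point, where $\rho$ is a large prime. The complicated family now consists of the projections along the osculating spaces of $\Phi$. Two changes are needed.
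\begin{enumerate}
\item The flag cannot be read off from the exponents, as it is in \cite{Huang}. We extract it from the set being estimated (Lemma \ref{L:flag}).
\item A digit in $\F_\rho^k$ may concentrate on a subvariety. We give each variable its own scale, and apply Rademacher's theorem in the space of scales. At almost every scale, it is then enough to work on a coordinate plane (Proposition \ref{P:pointwise}).
\end{enumerate}

Several other ingredients have precedents. Rescaling on residue classes goes back to Linnik and is central to \cite{Wooley}. Lemma \ref{L:flag} is a filtration argument of Harder--Narasimhan type, related to the critical subspaces of \cite{BCCT}. Lemma \ref{L:generic} is a generalized Wronskian argument, and osculating spaces and leading monomials play similar roles in \cite{GZ,GZK}. Lemma \ref{L:refine} is standard (compare \cite{ANSTV}). Lipschitz functions of the logarithmic scale were used in \cite{KS}, and with several parameters in \cite{CPZ}.

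\subsection*{Outline}
Section \ref{S:overview} states a restricted weak-type inequality and discusses two examples. Section \ref{S:reduce} deduces Theorem \ref{T:main} from it. Section \ref{S:boxes} introduces the boxes on which we rescale, and Section \ref{S:nested} constructs the nested kernels. These give an entropy inequality in Section \ref{S:entropy}, which is transferred to regular sets in Section \ref{S:refine}. Section \ref{S:rwt} proves the restricted weak-type inequality. Theorem \ref{T:scale} and Corollary \ref{C:main} are proved in Section \ref{S:remove}.

\subsection*{Notations}
Let $d:=\max_{\gamma\in\Gamma}|\gamma|$ and $\one:=(1,\dots,1)$. Inequalities between vectors are coordinatewise. Implicit constants depend on $\Gamma,p,q$ and on any indicated parameters. For a finite set $S$, we write $|S|$ for its cardinality and $\chi_S$ for its indicator function. We write $H(\cdot)$ and $H(\cdot\mid\cdot)$ for Shannon entropy and conditional entropy. All random variables take finitely many values. One map \textit{determines} another if the second is a function of the first.

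\section{Proof overview}\label{S:overview}
An \textit{edge} is a pair $(x,n)\in\Z^\Gamma\times\Z^k$. Its endpoints are
\[
\pi(x,n):=x,\qquad\pi_*(x,n):=y:=x+\Phi(n).
\]
Most of the article is devoted to the following statement.

\begin{theorem}\label{T:rwt}
Let $1<p<q<\infty$ and $\eps>0$. Every finite set $\Omega\subset\Z^\Gamma\times[N]^k$ satisfies
\begin{equation}\label{E:rwt}
|\Omega|\lesssim_\eps N^{\kappa(p,q)+\eps}\,|\pi_*(\Omega)|^{\frac1p}\,|\pi(\Omega)|^{\frac1{q'}}.
\end{equation}
\end{theorem}

\subsection{Examples}
For the Parsell--Vinogradov system, $K_j=j\binom{j+d}{d-1}$ is convex in $j$. Hence $\RR$ is given by
\[
0<\theta<\min\Big\{\frac k{Kp},\ \frac k{Kq'},\ \frac1{K_k-K_{k-1}}\Big\}.
\]

\begin{exmp}\label{Ex:quadratic}
Let $k=d=2$, so that $\Phi(n)=(n_1,n_2,n_1^2,n_1n_2,n_2^2)$, $K_1=3$, and $K=8$. Then $\RR$ is the triangle with vertices $(0,0)$, $(1,1)$, and $(\frac47,\frac37)$.
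\end{exmp}

\begin{exmp}\label{Ex:sextic}
Let $k=3$ and $d=6$, so that $K_2=112$ and $K=378$. Then $\RR$ is the trapezoid with vertices
\[
(0,0),\qquad\big(\tfrac{126}{266},\tfrac{125}{266}\big),\qquad\big(\tfrac{141}{266},\tfrac{140}{266}\big),\qquad(1,1).
\]
Just beyond its shorter parallel side, the norm is governed by the term $2-112\theta$, which comes from a plane of parameters $n$.
\end{exmp}

\subsection{Proof sketch for Example \ref{Ex:quadratic}}
This sketch is not used later. Choose an edge of $\Omega$ at random, and reveal the base-$\rho$ digits of $n$ one at a time. Suppose that each digit has entropy $u$ given $x$ and entropy $v$ given $y$, in units of $\log\rho$.

When $y$ is fixed, changing a digit of $n$ moves the corresponding digit of $x$, a vector in $\F_\rho^5$, along a tangent plane of $\Phi$. If the tangent planes at $x$ vary in both parameters, the nested kernels show that this digit of $x$ has entropy at least $\frac52v$. They also show that it retains at least $\frac32v$ modulo a tangent plane.

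Passing from a box to a sub-box reveals one digit of $n$, one digit of $x$, and one further digit of $x$ modulo a tangent plane. So each step contributes at least $u+4v$ to $\log_\rho|\Omega|$. If the tangent planes vary in one parameter only, the contribution is at least $u+3v$, and by symmetry we may then assume $u,v\leq1$. In either case, summing over the digits gives \eqref{E:rwt} at $(\frac47,\frac37)$.

\section{Reduce Theorem \ref{T:main} to Theorem \ref{T:rwt}}\label{S:reduce}
For finite $E,F\subset\Z^\Gamma$, write
\[
I_N(E,F):=|\{(x,n)\in F\times[N]^k:x+\Phi(n)\in E\}|=N^k\langle\A_N\chi_E,\chi_F\rangle.
\]

\begin{proof}[Proof of Theorem \ref{T:main} assuming Theorem \ref{T:rwt}]
For the lower bound, consider the ratio $I_N(E,F)|E|^{-1/p}|F|^{-1/q'}$. It equals $N^{k/p'}$ for $E=\Phi([N]^k)$, $F=\{0\}$, and it equals $N^{k/q}$ for $E=\{0\}$, $F=-\Phi([N]^k)$. Given $A$, let $F$ consist of the points $x$ with $x_\gamma\in[N^{|\gamma|}]$ when $\supp\gamma\subset A$, and $x_\gamma=0$ otherwise. Define $E$ in the same way with $[2N^{|\gamma|}]$. Counting only those $n$ supported in $A$ gives $I_N(E,F)\geq N^{|A|+K_A}$. So the ratio is $\gtrsim N^{|A|-K_A\theta}$.

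For the upper bound, Theorem \ref{T:rwt} gives the restricted weak-type version of \eqref{E:main} whenever $1<p<q<\infty$. Apply the Marcinkiewicz interpolation theorem to two points close to $(1/p,1/q)$, on a line through it that is not parallel to an axis. Since $\kappa$ is continuous, \eqref{E:main} follows. If $p=q$, then the norm is at most $1$ and $\kappa=k$. If $p=1$ or $q=\infty$, then the norm is $N^{k/q-k}$ or $N^{k/p'-k}$, respectively.
\end{proof}

\section{Boxes and rescaling}\label{S:boxes}
For $h\in\Z^k$, let $T_h$ be the $\Gamma\times\Gamma$ matrix whose $(\gamma,\beta)$ entry is $\binom\gamma\beta h^{\gamma-\beta}$ if $\beta\leq\gamma$, and $0$ otherwise. Its column with index $\beta$ is $\partial^\beta\Phi(h)/\beta!$. For $r\in\Z_{>0}^k$, let $\delta_r:=\operatorname{diag}(r^\gamma)$, and let $rn$ be the coordinatewise product. By \eqref{G1} and the binomial theorem,
\begin{equation}\label{E:symmetry}
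\begin{gathered}
\Phi(h+n)=\Phi(h)+T_h\Phi(n),\qquad T_hT_n=T_{h+n},\\
\Phi(rn)=\delta_r\Phi(n),\qquad\delta_rT_n=T_{rn}\delta_r.
\end{gathered}
\end{equation}
In particular, $T_h$ is an automorphism of $\Z^\Gamma$. Translating the cube $[N]^k$ therefore does not change the norm of $\A_N$.

Fix a prime $\rho>d$, and let $\F:=\F_\rho$. For $a\in\Z_{\geq0}^k$, write $\rho^a:=(\rho^{a_1},\dots,\rho^{a_k})$, and read $n\bmod\rho^a$ coordinatewise. By \eqref{E:symmetry}, the lattice
\[
\Lambda_a(n):=T_n\delta_{\rho^a}\Z^\Gamma
\]
and the coset $\Phi(n)+\Lambda_a(n)$ depend only on $n\bmod\rho^a$. Define three maps on edges:
\[
\phi_a:=(x,\ n\bmod\rho^a),\qquad\phi_a^*:=(y,\ n\bmod\rho^a),\qquad\psi_a:=(n\bmod\rho^a,\ x+\Lambda_a(n)).
\]
We call the fibers of $\psi_a$ the \textit{boxes of level $a$}. They play the role of the paraballs in \cite{Huang}. The following facts are immediate from \eqref{E:symmetry}.

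\begin{props}\label{Prop:boxes}\hfill
\begin{enumerate}
\item Each of $\phi_a,\phi_a^*$ determines $\psi_a$. The involution $(x,n)\mapsto(-y,n)$ interchanges the fibers of $\phi_a$ with those of $\phi_a^*$, and permutes the boxes of level $a$.
\item A fiber of $\phi_a$ is a union of $\rho$ fibers of $\phi_{a+e_i}$, and likewise for $\phi_a^*$. A box of level $a$ is a union of at most $\rho^{K+1}$ boxes of level $a+e_i$.
\item A box of level $a$ contains an edge $(x^0,n^0)$ with $0\leq n_i^0<\rho^{a_i}$ for all $i$. The substitution
\[
n=n^0+\rho^an',\qquad x=x^0+T_{n^0}\delta_{\rho^a}x'
\]
identifies the box with the set of all edges $(x',n')$, and
\[
y=x^0+\Phi(n^0)+T_{n^0}\delta_{\rho^a}\big(x'+\Phi(n')\big).
\]
For every $b\in\Z^k_{\geq0}$, it identifies the fibers of $\phi_{a+b},\phi^*_{a+b},\psi_{a+b}$ in the box with the fibers of $\phi_b,\phi_b^*,\psi_b$, respectively.
\end{enumerate}
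\end{props}

We call $n'\bmod\rho\in\F^k$ the \textit{digit of $n$ at level $a$}. Its $i$-th coordinate is $\lfloor n_i/\rho^{a_i}\rfloor\bmod\rho$.

\section{Auxiliary maps with nested kernels}\label{S:nested}
Let $X$ be a random vector in $\Z^\Gamma$, and let $b\geq0$ be an integer. For a subspace $W\leq\F^\Gamma$, let $\widetilde W$ be its preimage in $\Z^\Gamma$, and put
\begin{equation}\label{E:h}
h_b(W):=H\big(X\bmod\rho^{b+1}\mid X\bmod\rho^b\widetilde W\big).
\end{equation}
This is the entropy of the $b$-th digit of $X$ along the fibers of the projection with kernel $W$. The next lemma controls all these projections by a single chain. It is our substitute for the generalized Finner inequality of \cite{Huang}.

\begin{lemma}\label{L:flag}
There are subspaces $U_1<\dots<U_J=\F^\Gamma$ and weights $\mu_j\geq0$, with $\sum_j\mu_j\leq\log\rho$, such that
\begin{equation}\label{E:flag}
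h_b(W)\leq\sum_{j=1}^J\mu_j\dim(W\cap U_j)
\end{equation}
for every $W\leq\F^\Gamma$. Equality holds for $W=\F^\Gamma$.
\end{lemma}

\begin{proof}
Write $h=h_b$. This function is nondecreasing, and $0\leq h(W)\leq\dim W\cdot\log\rho$. The classes of $X$ modulo $\rho^b\widetilde U$ and modulo $\rho^b\widetilde W$ together determine the class associated with $U\cap W$. Each of them determines the class associated with $U+W$. Submodularity of entropy therefore gives
\begin{equation}\label{E:supermodular}
h(U)+h(W)\leq h(U\cap W)+h(U+W).
\end{equation}

Let $U_0:=0$. Given $U_{j-1}\neq\F^\Gamma$, choose $U_j>U_{j-1}$ to maximize the slope
\[
s_j:=\frac{h(U_j)-h(U_{j-1})}{\dim U_j-\dim U_{j-1}}.
\]
The slope from $U_{j-1}$ to $U_{j+1}$ is a weighted average of $s_j$ and $s_{j+1}$, and it is at most $s_j$. Hence $\log\rho\geq s_1\geq\dots\geq s_J\geq s_{J+1}:=0$. By \eqref{E:supermodular} and the choice of $U_j$,
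\begin{align*}
h(W\cap U_j)-h(W\cap U_{j-1})&\leq h\big((W\cap U_j)+U_{j-1}\big)-h(U_{j-1})\\
&\leq s_j\big(\dim(W\cap U_j)-\dim(W\cap U_{j-1})\big),
\end{align*}
with equality when $W=\F^\Gamma$. Summation by parts gives \eqref{E:flag} with $\mu_j:=s_j-s_{j+1}$.
\end{proof}

We will take $W$ to be an osculating space. For $c\in\F^k$ and $0\leq l\leq d$, let $W_l(c)\leq\F^\Gamma$ be the span of the columns of $T_c$ with index $|\beta|\leq l$. Thus $W_0(c)=0$, $W_1(c)$ is the tangent space, and $W_d(c)=\F^\Gamma$. Put
\[
D_{A,l}:=|\{\gamma\in\Gamma:\supp\gamma\subset A,\ |\gamma|>l\}|,\qquad\text{so that}\qquad\sum_{l=0}^{d-1}D_{A,l}=K_A.
\]
The following count is the only place where \eqref{G2} is used.

\begin{lemma}\label{L:count}
Let $A,B\subset\{1,\dots,k\}$ with $A\neq\emptyset$. Let $\Gamma(A,B)$ be the set of $\gamma\in\Gamma$ of the form $e_i+\gamma'$, where $i\in B$, $\gamma'\geq0$, and $\supp\gamma'\subset A$. For every $l$, at least $|B|D_{A,l}/|A|$ elements of $\Gamma(A,B)$ satisfy $|\gamma|>l$.
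\end{lemma}

\begin{proof}
For $i\notin A$, let $L_i$ be the number of $\gamma\in\Gamma(A,\{i\})$ with $|\gamma|>l$. Fix $j\in A$. By \eqref{G2}, the map $\gamma\mapsto\gamma-e_j+e_i$ sends the indices counted by $D_{A,l}$ that have $\gamma_j>0$ injectively to indices counted by $L_i$. Summing over $j$ gives $L_i\geq D_{A,l}/|A|$.

It follows that $D_{A\cup\{i\},l}\geq(1+1/|A|)D_{A,l}$. Since this holds for every nonempty $A$, the ratio $D_{A,l}/|A|$ is nondecreasing in $A$. In particular, $D_{A\setminus B,l}\leq|A\setminus B|\,D_{A,l}/|A|$. The number we want is
\[
D_{A,l}-D_{A\setminus B,l}+\sum_{i\in B\setminus A}L_i\geq\big(|A\cap B|+|B\setminus A|\big)\frac{D_{A,l}}{|A|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:generic}
Let $A\neq\emptyset$, let $\Pi\subset\F^k$ be a translate of the coordinate plane $\F^A$, and let $U\leq\F^\Gamma$. There is a nonzero polynomial $Q$ in the variables $(c_i)_{i\in A}$, of degree at most $d^2|\Gamma|$, such that
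\begin{equation}\label{E:generic}
\dim U-\dim(U\cap W_l(c))\geq\frac{D_{A,l}}{|A|}\dim(U\cap W_1(c)),\qquad0\leq l<d,
\end{equation}
for every $c\in\Pi$ with $Q(c)\neq0$.
\end{lemma}

\begin{proof}
Let $t$ be the point of $\Pi$ whose coordinates $t_i$, $i\in A$, are indeterminates. We work over the field of rational functions in these variables. For $\beta\in\Gamma$, let $w_\beta$ be the image modulo $U$ of the column of $T_t$ with index $\beta$. Put $w_\beta:=0$ for $\beta\notin\Gamma$. By \eqref{G1},
\[
\partial w_\beta/\partial t_i=(\beta_i+1)w_{\beta+e_i},\qquad i\in A.
\]

Order the multi-indices by degree and then lexicographically. Let $Z$ be the set of $\beta\in\Gamma$ for which $w_\beta$ is a linear combination of the $w_{\beta'}$ with $\beta'$ earlier than $\beta$. Differentiate such a relation in $t_i$. The order is invariant under translation and $\rho>d$, so
\[
\beta\in Z,\quad i\in A,\quad\beta+e_i\in\Gamma\quad\Longrightarrow\quad\beta+e_i\in Z.
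\]
With $B:=\{i:e_i\in Z\}$, this and \eqref{G1} give $\Gamma(A,B)\subset Z$.

For each $1\leq l\leq d$, choose a nonzero minor of maximal size in the matrix $(w_\beta)_{|\beta|\leq l}$, taking it to be $1$ if the matrix vanishes. Let $Q$ be the product of these minors. If $Q(c)\neq0$, then none of the ranks drops at $t=c$. The columns of $T_c$ are independent, so
\[
\dim(U\cap W_l(c))=|\{\beta\in Z:|\beta|\leq l\}|,\qquad0\leq l\leq d.
\]
Thus the left side of \eqref{E:generic} counts the $\beta\in Z$ with $|\beta|>l$, while $\dim(U\cap W_1(c))=|B|$. Now apply Lemma \ref{L:count}.
\end{proof}

\section{An entropy inequality for boxes}\label{S:entropy}
\begin{definition}\label{D:tree}
Let $A=\{i_1<\dots<i_m\}$ be nonempty, and let $R$ be a positive integer. A nonempty set $S\subset\F^k$ is an \textit{$(A,R)$-tree} if
\begin{itemize}
\item the coordinates outside $A$ are constant on $S$; and
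\item for each $1\leq r\leq m$ and each value of $(c_{i_1},\dots,c_{i_{r-1}})$ occurring in $S$, the coordinate $c_{i_r}$ takes exactly $R$ values.
\end{itemize}
\end{definition}

A nonzero polynomial $Q$ in $(c_i)_{i\in A}$ vanishes on at most a fraction $\deg Q/R$ of such a tree. Indeed, let $j$ be the degree of $Q$ in $c_{i_m}$. By induction on $m$, the coefficient of $c_{i_m}^j$ vanishes on a fraction at most $(\deg Q-j)/R$. Where it does not vanish, at most $j$ of the $R$ values of $c_{i_m}$ are roots.

\begin{proposition}\label{P:entropy}
Let $S$ be an $(A,R)$-tree. Let $(x,n)$ be a random edge such that $c:=n\bmod\rho$ is uniformly distributed on $S$ and independent of $x$. Then, for every integer $L\geq1$,
\begin{equation}\label{E:entropy}
H(\psi_{L\one})\geq H(\phi_{L\one}\mid\phi_0)+\sum_{l=0}^{d-1}\frac{D_{A,l}}{|A|}H\big(\phi^*_{(l+1)L\one}\mid\phi^*_{lL\one}\big)-C\Big(1+\frac LR\Big)\log\rho,
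\end{equation}
where $C$ depends only on $\Gamma$.
\end{proposition}

\begin{proof}
Write $x_{[b]}:=x\bmod\rho^b$ and $n_{[b]}:=n\bmod\rho^b$. Define $h_b$ by \eqref{E:h} with $X=x$. Since $c$ and $x$ are independent,
\[
h_{b,l}:=\frac1{|S|}\sum_{c'\in S}h_b(W_l(c'))=H\big(x_{[b+1]}\mid c,\ x\bmod\rho^b\widetilde W_l(c)\big).
\]
Note that $h_{b,d}=H(x_{[b+1]}\mid x_{[b]})$.

\textbf{Step 1.} Take the chain $U_j$ and the weights $\mu_j$ given by Lemma \ref{L:flag} for the digit $b$. For each $j$, the inequality \eqref{E:generic} with $U=U_j$ holds on all but a fraction $O(1/R)$ of $S$. Let $\E$ denote the average over $c\in S$. For $l<d$,
\begin{align}
\notag h_{b,d}-h_{b,l}&\geq\E\sum_j\mu_j\big(\dim U_j-\dim(U_j\cap W_l(c))\big)\\
\notag&\geq\frac{D_{A,l}}{|A|}\,\E\sum_j\mu_j\dim(U_j\cap W_1(c))-O\Big(\frac{\log\rho}R\Big)\\
\label{E:step1}&\geq\frac{D_{A,l}}{|A|}\,h_{b,1}-O\Big(\frac{\log\rho}R\Big).
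\end{align}
The first and last lines use Lemma \ref{L:flag}.

\textbf{Step 2.} Let $b\geq1$. Suppose that two edges have the same $y$, and have parameters $n$ and $n+\rho^bz$. By \eqref{E:symmetry}, their first components differ by $T_n\Phi(\rho^bz)$. This vector lies in $\rho^b\widetilde W_1(c)$, because $2b\geq b+1$. Hence $(y,n_{[b]})$ determines $c$ and $x\bmod\rho^b\widetilde W_1(c)$. Also $y$ and $x_{[b+1]}$ determine $n_{[b+1]}$, since each $n_i$ is a coordinate of $y-x$. Therefore
\begin{equation}\label{E:step2}
H(n_{[b+1]}\mid y,n_{[b]})\leq H(x_{[b+1]}\mid y,n_{[b]})\leq h_{b,1}.
\end{equation}
For $b=0$, the left side is at most $k\log\rho$.

\textbf{Step 3.} Write $\psi=\psi_{L\one}$. For $0\leq b<dL$ and $l=\lfloor b/L\rfloor$,
\[
\Lambda_{L\one}(n)\cap\rho^b\Z^\Gamma=T_n\Big(\prod_{\beta\in\Gamma}\rho^{\max\{|\beta|L,\,b\}}\Z\Big)\subset\rho^b\widetilde W_l(c).
\]
So $(\psi,x_{[b]})$ determines $c$ and $x\bmod\rho^b\widetilde W_l(c)$. It follows that
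\[
H(x_{[b+1]}\mid\psi,x_{[b]})\leq h_{b,l}.
\]
Since $\Lambda_{L\one}(n)\supset\rho^{dL}\Z^\Gamma$, the pairs $(\psi,x_{[dL]})$ and $(n_{[L]},x_{[dL]})$ determine each other. By the chain rule,
\begin{align*}
H(\psi)&=H(n_{[L]}\mid x_{[dL]})+H(x_{[dL]})-H(x_{[dL]}\mid\psi)\\
&\geq H(n_{[L]}\mid x)+\sum_{l=0}^{d-1}\ \sum_{lL\leq b<(l+1)L}(h_{b,d}-h_{b,l}).
\end{align*}
Insert \eqref{E:step1} and \eqref{E:step2}. The sum of $H(n_{[b+1]}\mid y,n_{[b]})$ over $lL\leq b<(l+1)L$ equals $H(\phi^*_{(l+1)L\one}\mid\phi^*_{lL\one})$, and \eqref{E:entropy} follows.
\end{proof}

\section{Refining \texorpdfstring{$\Omega$}{Omega}}\label{S:refine}
The independence assumed in Proposition \ref{P:entropy} can only be arranged on a small part of $\Omega$. Regularity ensures that this part has nearly the same entropies as the whole.

\begin{definition}\label{D:regular}
A nonempty finite set $\Omega$ is \textit{$\sigma$-regular} for a family of maps if, for each map in the family, the sizes of any two nonempty fibers in $\Omega$ differ by a factor of at most $\sigma^{-1}$.
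\end{definition}

\begin{lemma}\label{L:refine}
Given $T$ maps on a nonempty finite set $\Omega$, let $\sigma:=(4T)^{-1}(2+\log_2|\Omega|)^{-T}$. There is a $\sigma$-regular subset $\Omega'\subset\Omega$ with $|\Omega'|\geq\sigma|\Omega|$.
\end{lemma}

\begin{proof}
By dyadic pigeonholing, there are numbers $t_\phi$ and a subset $\Omega_1$, with $|\Omega_1|\geq4T\sigma|\Omega|$, having the following property. For each map $\phi$, every fiber in $\Omega$ that meets $\Omega_1$ has size in $(t_\phi/2,t_\phi]$. Then $|\phi(\Omega_1)|\leq2|\Omega|/t_\phi$.

As long as some nonempty fiber of some $\phi$ has fewer than $\sigma t_\phi$ remaining points of $\Omega_1$, delete those points. Each fiber is deleted at most once, so at most $2T\sigma|\Omega|$ points are lost. The remaining set is as required.
\end{proof}

\begin{lemma}\label{L:transfer}
Let $\Omega$ be a set of edges that is $\rho^{-1}$-regular for the maps $\phi_b,\phi_b^*,\psi_b$, $0\leq b\leq M\one$. Let $A\neq\emptyset$, $L\geq1$, and $a+dL\one\leq M\one$. Suppose that, for each $i\in A$, the $i$-th coordinate of the digit at level $a$ takes at least $R$ values on every nonempty fiber of $\phi_{a+\one-e_i}$ in $\Omega$. Then
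\begin{equation}\label{E:transfer}
\begin{aligned}
\log\frac{|\psi_{a+L\one}(\Omega)|}{|\psi_a(\Omega)|}\geq{}&\log\frac{|\phi_{a+L\one}(\Omega)|}{|\phi_a(\Omega)|}+\sum_{l=0}^{d-1}\frac{D_{A,l}}{|A|}\log\frac{|\phi^*_{a+(l+1)L\one}(\Omega)|}{|\phi^*_{a+lL\one}(\Omega)|}\\
&-\Big(C_R+\frac{CL}R\Big)\log\rho,
\end{aligned}
\end{equation}
where $C$ depends only on $\Gamma$, and $C_R$ only on $\Gamma$ and $R$.
\end{lemma}

\begin{proof}
Fix a nonempty fiber of $\phi_a$ in $\Omega$, and consider the digits at level $a$ that occur in it. Starting from any one of them, we can find $R$ digits that differ from it at most in coordinate $i_1$. From each of these, we can find $R$ digits that differ from it at most in coordinate $i_2$, and so on. Thus the digits of the fiber contain an $(A,R)$-tree.

There are at most $\rho^{kR^k}$ trees. So there is one tree $S$ such that the fibers whose digits contain $S$ have a union $\Omega_1$ of size at least $\rho^{-kR^k}|\Omega|$. Define a probability measure $\nu$ on $\Omega$ in three steps:
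\begin{itemize}
\item choose a fiber of $\phi_a$ in $\Omega_1$, with probability proportional to its size;
\item choose a digit uniformly from $S$;
\item choose uniformly an edge of that fiber with that digit.
\end{itemize}
A fiber of $\phi_a$ splits into at most $\rho^k$ fibers of $\phi_{a+\one}$, whose sizes differ by a factor of at most $\rho$. Hence each edge has $\nu$-mass at most $\rho^{k+1}/|\Omega_1|$.

Let $\phi$ be any of the maps for which $\Omega$ is regular. Its fibers have size at most $\rho|\Omega|/|\phi(\Omega)|$, so their $\nu$-mass is at most $\rho^{kR^k+k+2}/|\phi(\Omega)|$. Consequently
\begin{equation}\label{E:stable}
0\leq\log|\phi(\Omega)|-H_\nu(\phi)\leq(kR^k+k+2)\log\rho.
\end{equation}

Now condition $\nu$ on a box of level $a$, and rescale as in Properties \ref{Prop:boxes}(3). The box is a union of fibers of $\phi_a$, so $n'\bmod\rho$ is uniform on $S$ and independent of $x'$. Apply Proposition \ref{P:entropy}, and average over the boxes. Each of $\phi_{a+b},\phi^*_{a+b},\psi_{a+b}$ determines $\psi_a$. We therefore obtain \eqref{E:transfer} with $H_\nu(\phi)$ in place of each $\log|\phi(\Omega)|$. Finally, use \eqref{E:stable}.
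\end{proof}

\section{The restricted weak-type inequality}\label{S:rwt}
We prove Theorem \ref{T:rwt} by contradiction. For bounded $N$, the inequality \eqref{E:rwt} follows from the trivial bound
\begin{equation}\label{E:trivial}
|\Omega|\leq N^k\min\{|\pi(\Omega)|,|\pi_*(\Omega)|\}.
\end{equation}
So if the theorem fails, there are $\eps>0$, a sequence $N\to\infty$, and nonempty sets $\Omega=\Omega_N$ with
\begin{equation}\label{E:counter}
|\Omega|\geq N^{\kappa+\eps}|\pi_*(\Omega)|^{\frac1p}|\pi(\Omega)|^{\frac1{q'}},\qquad\kappa=\kappa(p,q).
\end{equation}
Since $1/p+1/q'=1+\theta>1$, \eqref{E:trivial} and \eqref{E:counter} imply $|\Omega|\leq N^{O(1)}$.

\subsection{Passing to a limit}
Let $M:=\lfloor\log\log N\rfloor$, and choose a prime $\rho\in[N^{1/M},2N^{1/M}]$. Then $\rho\to\infty$ and $M\log\rho=(1+o(1))\log N$. Apply Lemma \ref{L:refine} to the $3(M+1)^k$ maps $\phi_a,\phi_a^*,\psi_a$, $0\leq a\leq M\one$. Here
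\[
\log\sigma^{-1}=O\big((\log\log N)^{k+1}\big)=o(\log\rho).
\]
After decreasing $\eps$, we may therefore assume that $\Omega$ satisfies \eqref{E:counter} and is $\sigma$-regular, with $\sigma=\rho^{-o(1)}$.

For integer vectors $0\leq a\leq M\one$, define
\[
u_N\Big(\frac aM\Big):=\frac1{M\log\rho}\log\frac{|\phi_a(\Omega)|}{|\phi_0(\Omega)|}.
\]
Define $v_N$ and $g_N$ in the same way from $\phi^*_a$ and $\psi_a$. Extend these functions to $[0,1]^k$ by multilinear interpolation. By Properties \ref{Prop:boxes}(2), they vanish at $0$, are nondecreasing in each variable, and are uniformly Lipschitz. Moreover, the partial derivatives of $u_N$ and $v_N$ are at most $1$.

Along a subsequence, they converge uniformly to functions $u,v,g$ with the same properties. Since $\rho^M\geq N$, the maps $\phi_{M\one}$ and $\phi^*_{M\one}$ are injective on $\Omega$. Also $|\psi_{M\one}(\Omega)|\leq|\Omega|$. Rewrite \eqref{E:counter} as
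\[
\frac1{q'}\log\frac{|\Omega|}{|\pi(\Omega)|}+\frac1p\log\frac{|\Omega|}{|\pi_*(\Omega)|}-\theta\log|\Omega|\geq(\kappa+\eps)\log N.
\]
In the limit, the function $G:=u/q'+v/p-\theta g$ satisfies
\begin{equation}\label{E:limit}
G(0)=0,\qquad G(\one)\geq\kappa+\eps.
\end{equation}

\subsection{A differential inequality}
Write $\mathcal D:=\partial_1+\dots+\partial_k$.

\begin{proposition}\label{P:pointwise}
Let $s\in(0,1)^k$ be a point at which $u,v,g$ are differentiable. If $A:=\{i:\partial_iu(s)>0\}$ is nonempty, then
\begin{equation}\label{E:pointwise}
\mathcal Dg(s)\geq\mathcal Du(s)+\frac{K_A}{|A|}\mathcal Dv(s).
\end{equation}
The same holds with $u$ and $v$ interchanged.
\end{proposition}

\begin{proof}
Fix a positive integer $R$ and small numbers $h,\eta>0$. For $i\in A$, let $s^{(i)}:=s+2\eta(\one-e_i)$. If $\eta$ is small enough, differentiability gives
\[
u(s^{(i)}+\eta e_i)-u(s^{(i)})\geq\tfrac12\eta\,\partial_iu(s).
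\]
Break this increment into steps of length $1/M$. For large $N$, we find an integer vector $a^{(i)}$ whose $j$-th coordinate is $\lfloor M(s_j+2\eta)\rfloor$ for $j\neq i$, whose $i$-th coordinate $a_i$ satisfies $\lfloor Ms_i\rfloor\leq a_i\leq M(s_i+\eta)$, and for which
\[
|\phi_{a^{(i)}+e_i}(\Omega)|\geq\rho^{\partial_iu(s)/4}\,|\phi_{a^{(i)}}(\Omega)|.
\]
By regularity, every nonempty fiber of $\phi_{a^{(i)}}$ in $\Omega$ contains at least $\sigma^2\rho^{\partial_iu(s)/4}$ nonempty fibers of $\phi_{a^{(i)}+e_i}$. This number exceeds $R$ for large $N$.

For $i\notin A$, put $a_i:=\lfloor Ms_i\rfloor$, and let $a:=(a_1,\dots,a_k)$. For $i\in A$ and large $N$, we have $a+\one-e_i\leq a^{(i)}$, with equality in the $i$-th coordinate. Every nonempty fiber of $\phi_{a+\one-e_i}$ in $\Omega$ thus contains a nonempty fiber of $\phi_{a^{(i)}}$. So the $i$-th coordinate of the digit at level $a$ takes at least $R$ values on it.

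We may now apply Lemma \ref{L:transfer} with $L=\lfloor hM\rfloor$. Divide \eqref{E:transfer} by $M\log\rho$ and let $N\to\infty$. Since $a/M=s+O(\eta)+o(1)$, we get
\begin{align*}
g(s+h\one)-g(s)\geq{}&u(s+h\one)-u(s)\\
&+\sum_{l=0}^{d-1}\frac{D_{A,l}}{|A|}\big(v(s+(l+1)h\one)-v(s+lh\one)\big)-O\Big(\eta+\frac hR\Big).
\end{align*}
Let $R\to\infty$ and $\eta\to0$. Then divide by $h$ and let $h\to0$. Since $\sum_lD_{A,l}=K_A$, this gives \eqref{E:pointwise}. The last assertion follows by applying the involution in Properties \ref{Prop:boxes}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rwt}]
We claim that $\mathcal DG(s)\leq\kappa$ at every point $s$ as in Proposition \ref{P:pointwise}. Let
\[
A:=\{i:\partial_iu(s)>0\},\qquad B:=\{i:\partial_iv(s)>0\}.
\]
If both sets are empty, then $\mathcal DG(s)\leq0\leq\kappa$.

Suppose that $m:=|A|\geq\max\{|B|,1\}$. Then $\mathcal Du(s)$ and $\mathcal Dv(s)$ both lie in $[0,m]$. By \eqref{E:pointwise},
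\[
\mathcal DG(s)\leq\frac1{p'}\,\mathcal Du(s)+\Big(\frac1p-\frac{K_A\theta}m\Big)\mathcal Dv(s).
\]
At the four corners of $[0,m]^2$, this linear function takes the values
\[
0,\qquad\frac m{p'},\qquad\frac mp-K_A\theta,\qquad m-K_A\theta.
\]
The third value is at most $m/q$, because $K_A\geq m$. So all four are at most $\kappa$. The case $|B|>|A|$ is symmetric, with $u,v$ and $p,q'$ interchanged. This proves the claim.

By Rademacher's theorem, the claim applies at almost every point of the cube. By Fubini's theorem, it applies almost everywhere on almost every line parallel to $\one$. Integrate along such lines, and let them approach the diagonal. Since $G$ is Lipschitz, we obtain $G(\one)-G(0)\leq\kappa$. This contradicts \eqref{E:limit}.
\end{proof}

\section{The scale-invariant inequality}\label{S:remove}
To remove $N^\eps$, we descend from $N$ to a scale that depends only on the densities of the two sets. Let
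\[
\mathcal Q_N:=\{x\in\Z^\Gamma:|x_\gamma|\leq(2N+3)^{|\gamma|}\text{ for all }\gamma\}.
\]
For $E,F\subset\mathcal Q_N$, define the normalized quantities
\[
\iota:=N^{-k-K}I_N(E,F),\qquad\xi:=N^{-K}|E|,\qquad\zeta:=N^{-K}|F|.
\]
All three are $O(1)$.

We use the large sieve inequality in the following form \cite{Huxley}. Let $E$ lie in a box with side lengths $L_\gamma$, and let $\tau$ run over a subset of $(\mathbb R/\Z)^\Gamma$ that is $\delta$-separated in the maximum norm. Then
\begin{equation}\label{E:sieve}
\sum_\tau|\widehat{\chi_E}(\tau)|^2\lesssim|E|\prod_{\gamma\in\Gamma}(L_\gamma+\delta^{-1}).
\end{equation}

\subsection{Descending in scale}
\begin{lemma}\label{L:descent}
Let $N$ be large and $E,F\subset\mathcal Q_N$. There are an integer $N'\leq N/2$ and a finite family of pairs $E',F'\subset\mathcal Q_{N'}$ such that
\[
\iota\leq\E\iota'+O(N^{-\frac1{5d}}),\qquad\E|\xi'-\xi|+\E|\zeta'-\zeta|\lesssim N^{-\frac1{5d}}.
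\]
Here $\E$ is the average over the family, and the primed quantities are normalized at scale $N'$.
\end{lemma}

\begin{proof}
Let $Y:=N^{1/(2d)}$. As $\rho$ runs over the primes in $[Y,2Y]$, the nonzero points of the groups $(\rho^{-d}\Z/\Z)^\Gamma$ are distinct and $(2Y)^{-2d}$-separated. By \eqref{E:sieve} and Chebyshev's lower bound for the number of primes, one of these primes satisfies
\begin{equation}\label{E:equi}
\sum_{0\neq\tau\in(\rho^{-d}\Z/\Z)^\Gamma}\big(|\widehat{\chi_E}(\tau)|^2+|\widehat{\chi_F}(\tau)|^2\big)\lesssim N^{2K}\,\frac{\log N}Y.
\end{equation}

Put $N':=\lceil N/\rho\rceil$ and $\delta:=\delta_{\rho\one}$. For $n^0\in[\rho]^k$ and $w\in\prod_\gamma[\rho^{|\gamma|}]$, define
\[
F':=\{x':T_{n^0}(w+\delta x')\in F\},\qquad E':=\{y':\Phi(n^0)+T_{n^0}(w+\delta y')\in E\}.
\]
There are $\rho^{k+K}$ such pairs. If $z\in\mathcal Q_N$, the binomial theorem bounds the $\gamma$-th coordinates of $T_{-n^0}z$ and of $T_{-n^0}z+\Phi(-n^0)$ by $(2N+3+\rho)^{|\gamma|}$. So the $\gamma$-th coordinate of a point of $E'\cup F'$ is at most
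\[
\Big(\frac{2N+3}\rho+1\Big)^{|\gamma|}+1\leq(2N'+3)^{|\gamma|}
\]
in absolute value. Thus $E',F'\subset\mathcal Q_{N'}$.

By Properties \ref{Prop:boxes}(3), $I_N(E,F)$ is at most the sum of $I_{N'}(E',F')$ over the family. Since $\rho N'=N(1+O(\rho/N))$ and $\rho/N\leq2N^{-1/2}$, the first assertion follows.

For fixed $n^0$, the sets $E'$ correspond to the intersections of $E$ with the cosets of $T_{n^0}\delta\Z^\Gamma$. This lattice has index $\rho^K$ and contains $\rho^d\Z^\Gamma$. By Parseval's identity, $\E\big|\rho^K|E'|-|E|\big|^2$ is at most the left side of \eqref{E:equi}. The same holds for $F$. The Cauchy--Schwarz inequality now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:scale}]
The failure of \eqref{E:scale} when $\kappa>k-K\theta$ follows from Theorem \ref{T:main}. Since $\RR$ is open, the Marcinkiewicz interpolation theorem reduces the rest to proving
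\begin{equation}\label{E:goal}
I_N(E,F)\lesssim N^{k-K\theta}|E|^{\frac1p}|F|^{\frac1{q'}},\qquad(1/p,1/q)\in\RR.
\end{equation}
Tile $\Z^\Gamma$ by translates of $\prod_\gamma[N^{|\gamma|}]$. The part of $F$ in one tile interacts only with the part of $E$ in the corresponding translate of $\prod_\gamma[2N^{|\gamma|}]$. These larger boxes have bounded overlap, and $1/p+1/q'\geq1$. By H\"older's inequality and translation, we may therefore assume $E,F\subset\mathcal Q_N$. Then \eqref{E:goal} reads $\iota\lesssim\Delta$, where $\Delta:=\xi^{1/p}\zeta^{1/q'}\lesssim1$.

Choose $\eta>0$ so small that multiplying both $1/p$ and $1/q'$ by $1+\eta$ gives another point of $\RR$. Theorem \ref{T:main} at that point says that
\[
\iota\leq C_\eps N^\eps\Delta^{1+\eta}.
\]
Let $N_0$ be large, and let $\mathcal E(N)$ be the supremum of $\iota-C_\eps N_0^\eps\Delta^{1+\eta}$ over all $E,F\subset\mathcal Q_N$. Then $\mathcal E(N)\leq0$ for $N\leq N_0$.

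The function $(\xi,\zeta)\mapsto\Delta^{1+\eta}$ is H\"older continuous on bounded sets. Hence Lemma \ref{L:descent} gives a constant $c>0$, independent of $\eps$, such that
\[
\mathcal E(N)\leq\max_{N'\leq N/2}\mathcal E(N')+O_\eps(N_0^\eps N^{-2c}),\qquad N>N_0.
\]
Iterating, we get $\mathcal E(N)\lesssim_\eps N_0^{\eps-2c}$ for all $N$. With $\eps:=c\min\{1,\eta\}$, this yields
\[
\iota\lesssim N_0^{c\eta}\Delta^{1+\eta}+N_0^{-c}.
\]
We may assume $\Delta>0$. Taking $N_0$ to be a large constant multiple of $\Delta^{-1/c}$ gives $\iota\lesssim\Delta$.
\end{proof}

\subsection{Fractional integrals and other polynomial maps}
\begin{proof}[Proof of Corollary \ref{C:main}]
(1) On nonnegative functions, $\mathcal I_\lambda$ is bounded above by a constant times the sum over $j\geq0$ of $2^{j(k-\lambda)}$ times an average over a cube of side $\sim2^j$. It is bounded below by a constant times $N^{k-\lambda}$ times the average over $\one+[N]^k$. The position of a cube does not affect the norm, so Theorem \ref{T:main} settles the cases $\lambda\neq\kappa$.

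Now let $(1/p,1/q)\in\RR$ and $\lambda=k-K\theta$. We use Bourgain's summation argument. Write $(1/p,1/q)$ as the midpoint of two points $(1/p_i,1/q_i)\in\RR$, $i=0,1$, with $\theta_0<\theta<\theta_1$. By Theorem \ref{T:scale},
\[
\langle\mathcal I_\lambda\chi_E,\chi_F\rangle\lesssim\sum_{j\geq0}\min_{i=0,1}2^{jK(\theta-\theta_i)}|E|^{\frac1{p_i}}|F|^{\frac1{q_i'}}\lesssim|E|^{\frac1p}|F|^{\frac1{q'}}.
\]
This holds at every point of the open segment $\RR\cap\{k-K\theta=\lambda\}$. Marcinkiewicz interpolation along the segment gives the strong-type bound.

(2) We adapt the projection argument of \cite{HKLMY}. Choose $\Gamma'\subset\Gamma$ so that the monomials $n^\gamma$, $\gamma\in\Gamma'$, together with the leading parts of the $P_i$, form a basis of the span of all $n^\gamma$, $\gamma\in\Gamma$. Then
\[
K':=\sum_{\gamma\in\Gamma'}|\gamma|=K-\sum_i\deg P_i,
\]
and $(P(n),(n^\gamma)_{\gamma\in\Gamma'})=T\Phi(n)$ for a nonsingular integer matrix $T$. The average along $T\Phi$ acts as a copy of $\A_N$ on each coset of $T\Z^\Gamma$, so it satisfies \eqref{E:scale}. Apply it to the tensor product of $f$ with the indicator of $\prod_{\gamma\in\Gamma'}[2N^{|\gamma|}]$. If $\A_N^P$ denotes the average along $P$, we obtain
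\[
N^{K'/q}\|\A_N^Pf\|_{\ell^q}\lesssim N^{-K\theta}N^{K'/p}\|f\|_{\ell^p},
\]
which is the claim.
\end{proof}

\appendix
\section{A counterexample}
\begin{exmp}
Condition \eqref{G2} cannot be dropped from Theorem \ref{T:main}. Let $\Phi(n)=(n_1,n_2,n_2^2)$, which satisfies \eqref{G1}, and let $p=\frac32$, $q=3$. Formula \eqref{E:kappa} gives $\kappa=\frac23$. However, for
\[
F=[N]\times\{(0,0)\},\qquad E=[2N]\times\{(t,t^2):t\in[N]\},
\]
we have $I_N(E,F)=N^3$, while $|E|^{2/3}|F|^{2/3}\sim N^2$. So the norm of $\A_N$ is $\gtrsim N^{-1}$, which exceeds $N^{\kappa-2}=N^{-4/3}$ by a power of $N$.
\end{exmp}

\end{document}
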